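\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wu}{\bar u}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Gr}{\mathrm{Gr}_{\ge0}(N,M)}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sech}{sech}
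\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Stability of the multisolitons of the KP-II equation in $L^2(\R^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every regular multisoliton of the KP-II equation on $\R^2$ is modulationally stable and asymptotically stable under all perturbations in $L^2(\R^2)$. No weight, extra regularity, smallness or codimension condition is required.

For the line soliton, the distance to the set of modulated solitons is conserved up to an absolute constant, for data of any size. This proves a conjecture of Pompili.

The main step shows that a perturbation $g$ of a multisoliton is the B\"acklund transform of a function $u$ with $\|u\|_{L^2}\le\|g\|_{L^2}$. The inequality comes from the log-convexity of a Karlin--McGregor determinant.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the real solutions of the Kadomtsev--Petviashvili equation
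\begin{equation}\label{KP}\tag{KP-II}
u_t-6uu_x+u_{xxx}+3\de_x^{-1}u_{yy}=0
\end{equation}
that start at a finite $L^2(\R^2)$ distance from a multisoliton. The simplest multisoliton is the line soliton $\ph(x-4t)$, where $\ph=-2\sech^2$. The others are webs of line solitons, which may cross, merge and split. We show that each of these patterns survives an arbitrary $L^2$ perturbation for all time.

\subsection{The problem and the objects involved}

\subsubsection{Multisolitons}
Fix $0<N<M$ and $\lambda_1<\dots<\lambda_M$, and let $\theta_j=\lambda_jx+\lambda_j^2y-4\lambda_j^3t$. For $I\subset[M]=\{1,\dots,M\}$ and $\vartheta\in\R^M$, write $\vartheta(I)=\sum_{i\in I}\vartheta_i$ and $\Delta_I=\prod_{i<j,\ i,j\in I}(\lambda_j-\lambda_i)$.

Let $\Gr$ be the set of $N$-dimensional subspaces $A\subset\R^M$ whose Pl\"ucker coordinates $A_I$, $|I|=N$, are non-negative. The sets $I$ with $A_I>0$ are the \emph{bases} of $A$. The points of $\Gr$ with the same bases as $A$ form its \emph{positroid cell}. The multisoliton attached to $A$ is
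\[
U^A=-2\de_x^2\log\tau^A,\qquad \tau^A=\sum_IA_I\Delta_Ie^{\theta(I)} .
\]
These are exactly the Wronskian multisolitons that are regular at all times \cite{KW}. See \cite{CK} for their classification. The line soliton is the case $\lambda=(-1,1)$, $A=\R(1,1)$, and the $Y$-solitons occur for $M=3$.

\subsubsection{Modulations}
Orbital stability fails already for the line soliton, because distant parts of its crest are shifted by different amounts \cite{Miz15}. For this reason Pompili \cite{Pom} measures the distance to the line soliton by
\[
|\wu|_{L^2_\ph}^2=\inf\big\{\|h\|_{L^2(\R^2)}^2+\|\sigma'\|_{L^2(\R)}^2:\ \wu=\ph(x-\sigma(y))+h\big\}.
\]
For a multisoliton we let each phase $\theta_j$ vary slowly. For $\vartheta\in\R^M$ put
\[
p^A_I(\vartheta)=\frac{A_I\Delta_Ie^{\vartheta(I)}}{\sum_JA_J\Delta_Je^{\vartheta(J)}},\qquad
\U^A(\vartheta)=-\sum_{I,J}p^A_Ip^A_J\,(\lambda(I)-\lambda(J))^2,\qquad
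\omega^A_j(\vartheta)=\sum_{I\ni j,\ J\not\ni j}p^A_Ip^A_J .
\]
Then $U^A=\U^A(\theta)$. A \emph{modulated multisoliton} is a function $\U^A(\theta+\beta)$, where $\beta=\beta(t,x,y)\in\R^M$. The weight $\omega_j^A$ is concentrated on the crests whose position depends on the $j$-th phase. Thus $\sum_j\int\omega^A_j|\nabla\beta_j|^2$ takes the place of $\|\sigma'\|_{L^2}^2$.

\subsection{Earlier work}

\subsubsection{The line soliton}
Merle and Vega \cite{MV} used the Miura map to prove the $L^2$ stability of the KdV soliton. Mizumachi and Tzvetkov \cite{MT} extended the method to the line soliton on $\R\times\mathbb T$. On $\R^2$, Mizumachi \cite{Miz15,Miz18,Miz19} proved modulational and asymptotic stability for small perturbations that are localized or belong to $\de_xL^2$, under further regularity assumptions.

The work closest to ours is \cite{Pom}. It constructs the soliton addition map for small data in $\dot H^{-1/2,0}$, also for $(k,1)$-multisolitons. It deduces $L^2$ stability of the line soliton for perturbations in a codimension-1 submanifold of a small ball of a weighted space. It also conjectures that $|\cdot|_{L^2_\ph}$ is almost conserved for all small $L^2$ perturbations. We take from \cite{Pom} the idea of superposing elementary solutions of the Miura equation through the Cole--Hopf transformation.

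\subsubsection{Other multisolitons}
Mizumachi proved the linear stability of elastic $2$-line solitons \cite{Miz23}, and recently spectral and linear stability results for $Y$-solitons \cite{Miz26}. Wu \cite{Wu} studied small, regular and localized perturbations by inverse scattering, and states a uniform $L^\infty$ bound. To our knowledge, nonlinear stability in $L^2(\R^2)$ was not known for any multisoliton other than the line soliton.

\subsection{Main results, strategy and plan}
The Cauchy problem around $U^A$ is globally well-posed in $L^2$; see Proposition \ref{cauchy}. We write $\bx=(x,y)$ and $\|\cdot\|=\|\cdot\|_{L^2(\R^2)}$.

\begin{main}[Modulational stability]\label{A}
Let $A\in\Gr$ and $g\in L^2(\R^2)$, and let $\wu$ be the solution of \eqref{KP} with $\wu(0)=U^A(0)+g$. There are a point $B$ of the positroid cell of $A$ and a continuous map $\beta:\R\times\R^2\to\R^M$, smooth in $\bx$, such that for all $t\in\R$
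\begin{gather}
\|\wu(t)-\U^B(\theta+\beta)\|+\sum_j\big\|\omega_j^B(\theta+\beta)^{1/2}\,\nabla\beta_j\big\|\le C\|g\|,\label{A1}\\
|\beta(t,\bx)-\beta(t,\bx')|\le C\|g\|\min\{|\bx-\bx'|,|\bx-\bx'|^{1/2}\},\qquad |\beta(t,0)|\le C\|g\|(1+|t|).\label{A2}
\end{gather}
The constant $C$ depends only on $\lambda$ and on an upper bound for $\|g\|$. Moreover $\dist(A,B)\le C_AC\|g\|$, where $C_A$ depends only on $A$ and $\lambda$.
\end{main}

When $N=1$, the passage from $A$ to $B$ is just a constant shift of the phases.

\begin{main}[Asymptotic stability]\label{B}
In Theorem \ref{A} one can arrange that, for a solution $r$ of \eqref{KP} with $\|r(t)\|\le\|g\|$,
\[
\|\wu(t)-\U^B(\theta+\beta)-r(t)\|+\sum_j\big\|\omega_j^B(\theta+\beta)^{1/2}\,\nabla\beta_j\big\|+\frac{|\beta(t,0)|}t\longrightarrow0\qquad\text{as }t\to+\infty .
\]
For every $\sigma\in\R$ and $c>0$, the $L^2$ norm of $r(t)$ on $\{x+\sigma y>(3\sigma^2+c)t\}$ tends to zero.
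\end{main}

The crests lie near the lines $\theta_i=\theta_j$, that is $x+\sigma y=(3\sigma^2+(\lambda_j-\lambda_i)^2)t$ with $\sigma=\lambda_i+\lambda_j$. So the radiation $r$ falls behind all of them. We do not claim that $r$ scatters. Chen \cite{Chen} shows that localized solutions of \eqref{KP} do, but that general $L^2$ solutions need not.

\begin{main}[The line soliton]\label{C}
Every solution of \eqref{KP} with $\wu(0)\in\ph+L^2(\R^2)$ satisfies
\[
|\wu(t)|_{L^2_\ph}\le16\,|\wu(s)|_{L^2_\ph}\qquad\text{for all }s,t\in\R .
\]
In particular $\sup_t|\wu(t)|_{L^2_\ph}\le16\,\|\wu(0)-\ph\|$.
\end{main}

This proves the conjecture of \cite{Pom} quoted above, without smallness. For other multisolitons we do not know whether $C$ in Theorem \ref{A} can be made independent of $\|g\|$. We do not address the conjecture of \cite{Pom} on the value of the phase shift.

\subsubsection{Strategy}
The range of the addition map in \cite{Pom} has codimension one because preimages are required to lie in $\dot H^{-1/2,0}$. We only ask that they lie in $L^2$. We make no use of uniqueness of the elementary solutions at this regularity, and carry them along as part of the data. The proof has three parts.
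\begin{enumerate}
\item Adding a multisoliton to $u\in L^2$ gives a function within $O(\|u\|)$ of a modulated multisoliton (Section \ref{sec:space}).
\item The addition commutes with the flow, which conserves $\|u\|$ (Section \ref{sec:time}).
\item For $g\in C_c^\infty$, the function $U^A+g$ is obtained in this way from some $u$ with $\|u\|\le\|g\|$ (Section \ref{sec:range}).
\end{enumerate}
The constant $1$ in the third part lets us reach all $g\in L^2$. The identity behind it is a two-dimensional relative of the commutation proof of the KdV trace formula (compare \cite{BL}), and its sign comes from the Karlin--McGregor formula \cite{KMG}. Section \ref{sec:prelim} collects known tools, and Section \ref{sec:proofs} proves the theorems. The appendix proves the decay statement in Theorem \ref{B} for arbitrary $L^2$ solutions.

\subsection{Notation}
$\Wr$ is the Wronskian in $x$, and $\nabla=(\de_x,\de_y)$. We write $Kj$ for $K\cup\{j\}$, and $\R^K$ for the span of the coordinate vectors indexed by $K$. We put $\eta(s)=(1+e^{-s})^{-1}$ and $H^\infty=\bigcap_kH^k(\R^2)$. The function $\rho$ is a standard mollifier supported in the unit disc. The relation $f\asymp g$ means $f\lesssim g\lesssim f$.

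\section{Preliminaries: Darboux transformations, positroids and well-posedness}\label{sec:prelim}

\subsection{Darboux transformations}
The following algebraic facts are classical \cite{MS}. Let $L_u=\de_y-\de_x^2+u$ and $L_u^*=-\de_y-\de_x^2+u$. Given $\psi=e^V$, put $v=V_x$ and $u'=u-2v_x$. The equations $L_u\psi=0$, $L_{u'}^*(1/\psi)=0$ and
\begin{equation}\label{link}
V_y=v^2-\tfrac12(u+u')
\end{equation}
are equivalent. They imply $L_{u'}(\de_x-v)=(\de_x-v)L_u$ and the Miura equations
\begin{equation}\label{miura}
v_y-v_{xx}=(v^2-u)_x,\qquad v_y+v_{xx}=(v^2-u')_x .
\end{equation}
More generally, let $L_uf_k=0$ for $k\le n$, and suppose $\tau=\Wr(f_1,\dots,f_n)$ does not vanish. Then the operator $f\mapsto\Wr(f_1,\dots,f_n,f)/\tau$ intertwines $L_u$ and $L_{u'}$, where $u'=u-2\de_x^2\log|\tau|$. The kernel of its adjoint is spanned by
\begin{equation}\label{dual}
f_k^*=(-1)^{n-k}\Wr(f_1,\dots,\widehat{f_k},\dots,f_n)/\tau .
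\end{equation}
These functions solve $L_{u'}^*f^*_k=0$, and they transform as the dual basis of $(f_k)$. Also $\Wr(f_1^*,\dots,f^*_n)=\pm1/\tau$ and $f_k^{**}=\pm f_k$.

Suppose now that $(u,w)$ solves \eqref{KP} in the form
\begin{equation}\label{system}
w_x=u_y,\qquad u_t-6uu_x+u_{xxx}+3w_y=0,
\end{equation}
and that the $f_k$ also solve
\begin{equation}\label{lax}
f_t=-4f_{xxx}+6uf_x+3u_xf+3wf .
\end{equation}
Then $(u',\,w-2\de_x\de_y\log|\tau|)$ solves \eqref{system}. For $f=e^V$, the $x$-derivative of \eqref{lax} is
\begin{equation}\label{mkp}
v_t+(4v_{xx}+12vv_x+4v^3-6uv-3u_x)_x-3u_y=0 .
\end{equation}
The first equation of \eqref{miura} and \eqref{mkp} together form the mKP-II equation. This system is invariant under the Galilean symmetry, which evaluates $u$ and $v$ at $(t,x-\sigma y-3\sigma^2t,y+6\sigma t)$ and subtracts $\sigma/2$ from $v$.

We also use an observation of P\'olya \cite{Pol}. Let $\Wr(f_1,\dots,f_n)=\chi_1\cdots\chi_n$ for $n\le m$, with all $\chi_n>0$. For $x_1<\dots<x_m$,
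\begin{equation}\label{polya}
\det\big(f_n(x_l)\big)=\prod_l\chi_1(x_l)\int_{x_1<\xi_1<x_2<\dots<\xi_{m-1}<x_m}\det\big((f_{n+1}/\chi_1)'(\xi_l)\big)\,d\xi .
\end{equation}
By iteration, the determinant is an integral of a product of values of the $\chi_n^{\pm1}$. Hence it is positive, and it changes by a bounded factor when the $\chi_n$ do.

\subsection{Positroids}
For a subspace $A$ of dimension $N$ and $C\subset[M]$, let
\begin{equation}\label{rank}
\rk_A(C)=N-\dim(A\cap\R^{[M]\setminus C})=|C|-\dim(A^\perp\cap\R^C).
\end{equation}
If $A_I\ne0$, then $|I\cap C|\le\rk_A(C)$. A \emph{cyclic interval} is an interval of $[M]$ or the complement of one. By \cite{Oh} and \cite[\S5]{ARW}:
\begin{equation}\label{oh}
\text{for }A\in\Gr,\quad A_I>0\iff|I\cap C|\le\rk_A(C)\text{ for every cyclic interval }C .
\end{equation}
For distinct weights $\vartheta_j$, the greedy algorithm shows that exactly one basis maximizes $\vartheta(I)$, and that every other basis can be improved by exchanging one element. We denote by $I_*$ and $I^*$ the bases that minimize and maximize $\lambda(I)$.

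\begin{lemma}\label{exchange}
Let $q_I$ be the Pl\"ucker coordinates of a point of $\Gr$, with $\sum q_I=1$. If $I,J$ are bases and $j\in I\setminus J$, there is a basis $I'=(I\setminus\{j\})\cup\{i\}$, $i\neq j$, such that
\[
q_Iq_J\le N\min\{q_I/q_{I'},\,q_{I'}/q_I\}.
\]
\end{lemma}
\begin{proof}
The Pl\"ucker relation that exchanges $j$ with the elements of $J\setminus I$ gives $q_Iq_J\le Nq_{I'}$ for some such $I'$. Also $q_Iq_J\le q_I$, and $q_I,q_{I'}\le1$.
\end{proof}

Each derivative of $U^A$ is a cumulant of order at least two of the probability $(p_I^A(\theta))$. It is therefore $O(\sum_j\omega_j^A(\theta))$. By Lemma \ref{exchange}, on bounded time intervals
\begin{equation}\label{lines}
|\nabla^kU^A|\lesssim_k\sum_j\omega^A_j(\theta)\lesssim\sum_{i<j}e^{-c|x+(\lambda_i+\lambda_j)y|}.
\end{equation}

\subsection{Well-posedness}
Let $S=-\de_x^3-3\de_x^{-1}\de_y^2$. We use the Bourgain spaces $X_T\subset C([-T,T];L^2)$ of Molinet, Saut and Tzvetkov \cite[\S4]{MST}. For $T\le1$ and some $\delta>0$ they satisfy
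\[
\Big\|e^{tS}g+\int_0^te^{(t-s)S}\big(\de_x(h_1h_2)+f\big)ds\Big\|_{X_T}\lesssim\|g\|+T^\delta\big(\|h_1\|_{X_T}\|h_2\|_{X_T}+\|f\|_{L^2_{t,x,y}}\big),
\]
together with the versions with derivatives. Their modulation exponent exceeds $\frac12$. So they inherit from $e^{tS}$ the local smoothing estimate \cite[Lemma 3.2]{KZ}
\begin{equation}\label{smoothing}
\|h_x\|_{L^\infty_xL^2_{t,y}}+\|\de_x^{-1}h_y\|_{L^\infty_xL^2_{t,y}}\lesssim\|h\|_{X_T},
\end{equation}
as well as its images under the Galilean symmetry.

\begin{proposition}\label{cauchy}
Let $U=U^A$ or $U=0$.
\begin{enumerate}
\item[(a)] For $g\in L^2$ there is a unique $h$, belonging to $X_T$ for all $T$, such that
\[
h(t)=e^{tS}g+3\int_0^te^{(t-s)S}\de_x(h^2+2Uh)\,ds .
\]
It depends continuously on $g$ in $C([-T,T];L^2)$, and $H^\infty$ regularity persists. We call $U+h$ the solution with datum $U(0)+g$.
\item[(b)] Let $h$ be weakly continuous in time, with $h\in L^\infty_{\loc}(\R;L^2\cap L^\infty)$ and $h_x\in L^\infty_{\loc}(\R;L^2)$. If $U+h$ solves the $x$-derivative of \eqref{KP} in distributions, then it is the solution in {\rm(a)}.
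\item[(c)] Let $U=0$. Then $\|h(t)\|=\|g\|$. If $g_n\rightharpoonup g$ in $L^2$, then $h_n(t)\rightharpoonup h(t)$ for all $t$, and $h_n\to h$ in $L^2_{\loc}(\R^3)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) is \cite{Bou} for $U=0$, and \cite[Theorem 1.2]{MST} for the line soliton. The contraction argument there uses the background only through the bound $\|\de_x(Uh)\|_{L^2_{t,x,y}}\lesssim\|h\|_{X_T}$ and its differentiated forms. These follow from \eqref{lines} and the Galilean images of \eqref{smoothing}. The identity $\frac d{dt}\|h\|^2=6\int U_xh^2$ makes the solution global.

In (b), the Fourier transform gives the Duhamel formula. The forcing is in $L^2_{t,x,y}$, so $h\in X_T$.

In (c), the sequence $h_n$ is bounded in $X_T$. By \eqref{smoothing}, $\de_xh_n$ and $w_n=\de_x^{-1}\de_yh_n$ are bounded in $L^2_{\loc}$. Together with \eqref{system}, this gives compactness in $L^2_{\loc}(\R^3)$. Each limit point lies in $X_T$ and solves the equation with datum $g$, so it equals $h$.
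\end{proof}

\section{The multisoliton addition map at fixed time}\label{sec:space}

In this section $t$ is a fixed parameter.

\subsection{B\"acklund cubes}
We begin with one Darboux step that adds no soliton. It preserves the $L^2$ norm.

\begin{lemma}\label{one}
Let $u,u'\in L^2$, $z\in L^\infty_yL^2_x$ and $\mu\in\R$ satisfy
\begin{equation}\label{burgers}
u'=u-2z_x,\qquad z_y=(z_x+2\mu z+z^2-u)_x .
\end{equation}
Then $\|u'\|=\|u\|$, and
\begin{equation}\label{energy}
\|z(\cdot,y)\|_{L^2_x}^2=\frac12\int_{-\infty}^y\int_\R(u^2-u'^2)\,dx\,dy' .
\end{equation}
In particular $\|z(\cdot,y)\|_{L^2_x}\to0$ as $y\to\pm\infty$, and $\|z\|_{L^\infty_yL^2_x}+\|z_x\|+\|z\|_{L^6}\lesssim\|u\|$.
\end{lemma}
\begin{proof}
Locally in $y$ we have $z\in L^2_yH^1_x$ and $z_y\in L^2_yH_x^{-1}$. So for $\delta>0$
\[
\frac d{dy}\int(|z|-\delta)_+^2\,dx=-2\int_{|z|>\delta}z_x(z_x-u)\,dx=\frac12\int_{|z|>\delta}(u^2-u'^2)\,dx .
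\]
Since $z_x\in L^2(\R^2)$ and $\|z\|_{L^\infty_x}^2\le\|z\|_{L^2_x}\|z_x\|_{L^2_x}$, the integral on the left vanishes along sequences $y\to\pm\infty$. Integrate from each end and let $\delta\to0$, noting that $u=u'$ a.e.\ on $\{z=0\}$. This gives \eqref{energy} and $\|u'\|=\|u\|$. The $L^6$ bound follows from the same interpolation inequality.
\end{proof}

\begin{definition}
A \emph{cube} is a family $(u_K,Z_K)_{K\subset[M]}$, with $u_K\in L^2(\R^2)$, $Z_K\in C(\R^2)$ and $Z_\emptyset=0$, that has the following properties. For $j\notin K$, the function $z_{K,j}=\de_x(Z_{Kj}-Z_K)$ belongs to $L^\infty_yL^2_x$. For distinct $i,j\notin K$,
\begin{gather}
u_{Kj}=u_K-2\de_xz_{K,j},\qquad \de_y(Z_{Kj}-Z_K)=2\lambda_jz_{K,j}+z_{K,j}^2-\tfrac12(u_K+u_{Kj}),\label{c1}\\
\exp(Z_{Kij}-Z_{Ki}-Z_{Kj}+Z_K)=1+\frac{z_{K,j}-z_{K,i}}{\lambda_j-\lambda_i}.\label{c2}
\end{gather}
We write $u=u_\emptyset$, $z_j=z_{\emptyset,j}$, $v_j=\lambda_j+z_j$, $\tau_K=\Delta_Ke^{\theta(K)+Z_K}$ and $\psi_j=\tau_{\{j\}}$. The \emph{addition of $B\in\Gr$} to the cube is
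\begin{equation}\label{add}
\wu=u-2\de_x^2\log\tau,\qquad\tau=\sum_{|I|=N}B_I\tau_I .
\end{equation}
\end{definition}

An \emph{elementary solution} for $u\in H^\infty$, with parameter $\mu$, is a smooth $\psi>0$ such that $L_u\psi=0$ and such that $z=\de_x\log\psi-\mu$ satisfies $z\in L^\infty_yL^2_x$ and $z_x\in L^2$.

\begin{lemma}\label{smooth}
Let $\psi_1,\dots,\psi_M$ be elementary solutions for $u\in H^\infty$, with parameters $\lambda_j$. Then the Wronskians $\tau_K=\Wr(\psi_j:j\in K)$ are positive and define a cube. Moreover $z_{K,j}\in L^\infty$ and $u_K,\nabla z_{K,j}\in H^\infty$, with bounds depending only on $\lambda$ and the Sobolev norms of $u$.
\end{lemma}
\begin{proof}
By Lemma \ref{one}, $z_j\in L^6$. Interior parabolic regularity for \eqref{burgers} on unit squares then bounds $z_j$ and all its derivatives. Next, $\de_xz_j\in L^2$ solves a linear parabolic equation with smooth bounded coefficients and forcing $-u_{xx}$. Hence $\nabla z_j\in H^\infty$, and $z_j\to0$ at infinity.

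For $i<j$, the function $d=v_j-v_i$ solves $d_y=d_{xx}+((v_i+v_j)d)_x$, and it tends to $\lambda_j-\lambda_i$ at infinity. By the maximum principle $\inf d>0$. Thus $\de_x\log d\in H^\infty$. It follows that, for every $j\neq i$, the function $|v_j-v_i|\psi_j=\pm(\de_x-v_i)\psi_j$ is an elementary solution for $u-2\de_xv_i$, with parameter $\lambda_j$.

By induction, $\tau_{Kj}/\tau_K$ is an elementary solution for $u_K=u-2\de_x^2\log\tau_K$. Adding the indices in increasing order shows that $\tau_K>0$. Now \eqref{c1} is \eqref{link}, and \eqref{c2} is Jacobi's identity $\Wr(\tau_{Ki},\tau_{Kj})=\tau_K\tau_{Kij}$ for $i<j$.
\end{proof}

For the rest of the section we fix a cube and put $\eps=\|u\|$. Implicit constants depend only on $\lambda$ and on an upper bound for $\eps$. Let
\[
F=\sum_K|u_K|,\qquad H=F+\sum_{K,j}|z_{K,j}|^3,\qquad D_j(K)=Z_{K\cup\{j\}}-Z_{K\setminus\{j\}} .
\]
By Lemma \ref{one}, $\|u_K\|=\eps$ for all $K$, and $\|H\|\lesssim\eps$.

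\begin{lemma}\label{bounds}
For $i<j$ we have $v_j-v_i\asymp1$. Moreover
\begin{gather}
|D_j(K)-D_j(K')|\lesssim\min\Big\{\eps,\sum_{k\in K\triangle K'}(|z_j|+|z_k|+F)\Big\},\label{b1}\\
|z_{K,j}|+z_{K,j}^2+|\nabla D_j(K)|\lesssim|z_j|+H,\label{b2}\\
|Z_K(\bx)-Z_K(\bx')|\lesssim\eps\max\{|\bx-\bx'|^{1/4},|\bx-\bx'|^{1/2}\}.\label{b3}
\end{gather}
A sequence of cubes with $\|u\|$ and $Z_j(0)$ bounded has a subsequence that converges to a cube. The convergence is weak in $L^2$ for $u_K$, locally uniform for $Z_K$, and in $L^3_{\loc}$ for $z_{K,j}$.
\end{lemma}
\begin{proof}
Let $R$ be the exponent in \eqref{c2}. Both $e^R-1$ and $R_x=z_{Ki,j}-z_{K,j}$ are $O(\eps)$ in $L^\infty_yL^2_x$. Therefore
\[
e^R-1-R=\int_{-\infty}^x(e^R-1)R_x\,dx'=O(\eps^2),
\]
and so $|R|\lesssim\eps$. Now \eqref{c2} gives $v_j-v_i\asymp1$, $|R|\lesssim|z_{K,i}|+|z_{K,j}|$ and $|R_x|\lesssim F$. The last bound yields $|z_{K,j}-z_j|\lesssim F$. Estimates \eqref{b1} and \eqref{b2} follow, using \eqref{c1} and $z^2\le|z|+|z|^3$.

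For \eqref{b3}, increments in $x$ are bounded by the Cauchy--Schwarz inequality. For an increment $h>0$ in $y$, average over an $x$-interval of length $l$. By \eqref{b2}, the increment is $\lesssim\eps(l^{1/2}+hl^{-1/2}+h^{1/2}l^{-1/2})$. Take $l=\max\{h,h^{1/2}\}$.

Compactness of $Z_K$ follows from \eqref{b1} and \eqref{b3}. Interpolation with the $L^2$ bound on $\de_x^2Z_K$ gives convergence of $z_{K,j}$ in $L^2_\loc$, and then in $L^3_\loc$ by the $L^6$ bound. So \eqref{c1} and \eqref{c2} pass to the limit.
\end{proof}

\subsection{Construction of the modulations}
Fix $B\in\Gr$, and put $q_I=B_I\prod_{i\in I}\psi_i$. Let $\mathcal N$ be the family of functions $\nu=\log(q_J/q_I)$, where $I$ and $J=(I\setminus\{i\})\cup\{j\}$ are bases of $B$ and $i<j$. Each has the form
\begin{equation}\label{nu}
\nu=\theta_j-\theta_i+Z_j-Z_i+\text{const},
\end{equation}
and we say that it \emph{involves} $i$ and $j$. The weight $\ba=\sum_{\nu\in\mathcal N}\eta(\nu)$ is bounded. It increases in $x$, and it is small behind the solitons. Define
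\begin{equation}\label{beta}
\zeta_I=B_I\tau_I/\tau,\qquad b_j=\sum_L\zeta_LD_j(L),\qquad\beta_j=\rho*b_j .
\end{equation}

\begin{proposition}\label{static}
Let $\wu$ be given by \eqref{add}, and let $I_*$ be the minimal basis of $B$. Then $\|\beta_j-Z_j\|_{L^\infty}+\|\nabla\beta_j\|_{L^\infty}\lesssim\eps$, and
\[
\|\wu-\U^B(\theta+\beta)-u_{I_*}\|^2+\sum_j\int\omega^B_j(\theta+\beta)|\nabla\beta_j|^2\lesssim\int\ba F^2\lesssim\eps^2 .
\]
The constants do not depend on $B$ or $t$.
\end{proposition}
\begin{proof}
By \eqref{b1}, $|b_j-Z_j|\lesssim\eps$. With \eqref{b3}, this gives the $L^\infty$ bounds. It also shows that $e_I:=Z_I-\beta(I)$ is $O(\eps)$, and that
\[
\zeta_I\asymp p_I^B(\theta+\beta)\asymp q_I\Big/\sum_Jq_J .
\]
We may therefore replace $\omega_j^B(\theta+\beta)$ by $\omega_j=\sum_{I\ni j,\,J\not\ni j}\zeta_I\zeta_J$. By \eqref{b3}, $\omega_j$ changes by a bounded factor over unit distances. Call $f$ \emph{admissible} if $\|f\|^2\lesssim\int\ba F^2$.

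\step1 \emph{The weights.} Lemma \ref{exchange} gives the first estimate below. The second holds because a basis other than $I_*$ can be lowered by one exchange:
\begin{equation}\label{weights}
\omega_j\lesssim\sum_{\nu\text{ involving }j}e^{-|\nu|}\lesssim\ba,\qquad1-\zeta_{I_*}\lesssim\ba .
\end{equation}
For $z=z_{K,j}$ and any $x_0$, the interpolation inequality on a half-line gives
\begin{equation}\label{halfline}
\int_{x>x_0}z^6\,dx\lesssim\int_{x>x_0}F^2\,dx .
\end{equation}
Since $\ba$ increases in $x$, it follows that $\ba^{1/2}H$ is admissible.

\step2 \emph{The function $\omega_j^{1/2}z_j$ is admissible.} Let $\nu$ involve $i<j$, and put $s=|z_i|+|z_j|$. By \eqref{c1},
\[
\nu_x=v_j-v_i\asymp1,\qquad\nu_y=(\lambda_i+\lambda_j)\nu_x+O(s+F).
\]
For $k\in\{i,j\}$, the function $z=z_k$ satisfies
\[
\tfrac12(z^2)_y=\big(\lambda_kz^2+\tfrac23z^3+z(z_x-u)\big)_x-z_x(z_x-u).
\]
Multiply by $\eta(\nu)$ and integrate over $|y|<Y$. By Lemma \ref{one}, the boundary terms are $o(1)$ as $Y\to\infty$. We obtain
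\[
\frac{|\lambda_i+\lambda_j-2\lambda_k|}2\int\eta'(\nu)\nu_xz_k^2\lesssim\int\eta'(\nu)(s^3+Fs^2+Fs)+\int\eta(\nu)F^2+o(1).
\]
The coefficient on the left is $(\lambda_j-\lambda_i)/2$ for both values of $k$. Add the two inequalities, and absorb using $s^3+Fs^2+Fs\le\delta s^2+C_\delta H^2$. Since $e^{-|\nu|}\asymp\eta'(\nu)\le\eta(\nu)$, we get $\int e^{-|\nu|}s^2\lesssim\int\ba H^2$. The claim follows from \eqref{weights}.

\step3 \emph{The gradients.} We have
\[
\nabla b_j=\sum_L\zeta_L\nabla D_j(L)+\frac12\sum_{L,L'}\zeta_L\zeta_{L'}\big(D_j(L)-D_j(L')\big)\nabla\log\frac{\tau_L}{\tau_{L'}} .
\]
Here $|\nabla\log(\tau_L/\tau_{L'})|\lesssim1+H$, and $\zeta_L\zeta_{L'}\le\omega_k$ for $k\in L\triangle L'$. By \eqref{b1} and \eqref{b2},
\[
|\nabla b_j|\lesssim|z_j|+H+\sum_k\omega_k|z_k| .
\]
So $\omega_j^{1/2}\nabla b_j$ is admissible. Because $\omega_j$ varies by bounded factors on unit discs, Minkowski's inequality shows that $\omega_j^{1/2}\nabla\beta_j$ and $\omega_j^{1/2}(\beta_j-b_j)$ are admissible too.

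\step4 \emph{The profile.} Differentiating \eqref{add} gives
\[
\wu=\sum_I\zeta_Iu_I-\sum_{I,J}\zeta_I\zeta_J\big(\lambda(I)-\lambda(J)+\de_x(Z_I-Z_J)\big)^2 .
\]
The first sum is $u_{I_*}+O(\ba F)$. Telescoping from $I$ to $J$,
\[
Z_I-Z_J=\sum_{j\in I\triangle J}\pm D_j(L_j),\qquad L_j\triangle I\subset I\triangle J,
\]
with the plus sign when $j\in I$. By \eqref{b2}, dropping $\de_x(Z_I-Z_J)$ from the second sum costs $O(\sum_j\omega_j(|z_j|+H))$, which is admissible.

It remains to replace $\zeta_I$ by $p_I^B(\theta+\beta)$, which is proportional to $\zeta_Ie^{-e_I}$. Along the path $\zeta_Ie^{-se_I}$, normalized, the derivative of the variance of $\lambda(I)$ is the covariance of $e_I$ with a bounded quantity. So the error is $O(\sum\zeta_I\zeta_J|e_I-e_J|)$. Now
\[
e_I-e_J=\sum_{j\in I\triangle J}\pm\Big(b_j-\beta_j+\sum_L\zeta_L\big(D_j(L_j)-D_j(L)\big)\Big).
\]
If $k\in L\triangle L_j$, then $k\in L\triangle I$ or $k\in I\triangle J$. In either case $\zeta_I\zeta_J\zeta_L\le\min\{\omega_j,\omega_k\}$. By \eqref{b1}, the error is
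\[
O\Big(\sum_k\omega_k\big(|b_k-\beta_k|+|z_k|+F\big)\Big),
\]
which is admissible.
\end{proof}

\section{The addition map and the flow}\label{sec:time}

We use a theorem of Kenig and Martel \cite[Theorem 1]{KM}. If $v_0$ and $\de_x^{-1}\de_yv_0$ belong to $H^\infty$, then mKP-II has a global solution with datum $v_0$ such that $v,\de_x^{-1}v_y\in C(\R;H^\infty)$. Its Miura image $u=v_x+v^2-\de_x^{-1}v_y$ solves \eqref{KP}, and $(u,v)$ satisfies \eqref{miura} and \eqref{mkp}.

\begin{lemma}\label{evolve}
Let $u\in C(\R;H^\infty)$ solve \eqref{KP}, and let $w=\de_x^{-1}u_y$. Let $\psi_0$ be an elementary solution for $u(0)$ with parameter $\mu$, such that $Z=\log\psi_0-\mu x-\mu^2y$ is bounded. Then \eqref{lax} has a solution $\psi$ with $\psi(0)=\psi_0$ such that $\psi(t)$ is an elementary solution for $u(t)$, with parameter $\mu$, for every $t$.
\end{lemma}
\begin{proof}
By the Galilean symmetry we may assume $\mu=0$. Integration by parts gives $\|Z_x\|_{L^4}^2\le3\|Z\|_{L^\infty}\|Z_{xx}\|$. Hence $Z_y=Z_{xx}+Z_x^2-u(0)\in L^2$. Let $Z^n$ be $Z$ multiplied by a smooth cutoff function of $(x/n,y/n^2)$. Then $Z^n_{xx}\to Z_{xx}$ and $Z^n_y\to Z_y$ in $L^2$, and $Z_x^n\to Z_x$ in $L^4$.

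Let $v^n$ be the Kenig--Martel solution with datum $Z^n_x$, and let $u^n$ be its Miura image. Then $u^n(0)\to u(0)$ in $L^2$, and so $u^n\to u$ in $C([-T,T];L^2)$. The bounds of Lemma \ref{one} hold for $v^n(t)$ uniformly in $n$ and $t$. With \eqref{miura}, they confine $v^n(t)$ to a compact subset of $L^3_\loc$. By \eqref{mkp}, the $v^n$ are equicontinuous in $t$ as distributions. So a subsequence converges in $C([-T,T];L^3_\loc)$ for every $T$.

The limit $v$ solves \eqref{miura} and \eqref{mkp}, with $v(0)=Z_x$, and it obeys the same bounds. As in Lemma \ref{smooth}, $v$ and its spatial derivatives are bounded, locally uniformly in $t$. By \eqref{smoothing}, $w$ and its spatial derivatives are in $L^2_\loc(\R^3)$. Equations \eqref{miura}, \eqref{mkp} and \eqref{system} show that the form
\[
v\,dx+(v_x+v^2-u)\,dy+(-4v_{xx}-12vv_x-4v^3+6uv+3u_x+3w)\,dt
\]
is closed. We take for $\log\psi$ its primitive that equals $Z$ at $t=0$.
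\end{proof}

The function $\psi$ and its spatial derivatives are absolutely continuous in $t$. This suffices for the identities of Section \ref{sec:prelim}, which contain only one time derivative.

\begin{proposition}\label{flow}
Let $\psi_1,\dots,\psi_M$ be elementary solutions for $u(0)\in H^\infty$, with all $Z_j$ bounded. Suppose that the addition of $B$ to their cube equals $U^A(0)+g$, where $g\in H^\infty$. Evolve $u$ by \eqref{KP}, and the $\psi_j$ by Lemma \ref{evolve}. Then every $u_K$ is a solution of \eqref{KP}, and the function $\wu$ in \eqref{add} is the solution with datum $U^A(0)+g$. Moreover
\begin{equation}\label{time}
\de_t(Z_j-Z_i)=\Big[-4(v_k^3-\lambda_k^3)-4\de_x^2v_k-6\de_x(v_k^2)+6uv_k\Big]_{k=i}^{k=j}.
\end{equation}
\end{proposition}
\begin{proof}
Lemma \ref{smooth} provides a cube at each time, and \eqref{time} follows from \eqref{lax}. By the Cauchy--Binet formula, $\tau$ is a Wronskian of linear combinations of the $\psi_j$. So $u_K$ and $\wu$ solve \eqref{system}. It remains to check the hypotheses of Proposition \ref{cauchy}(b), which are clear for $u_K$.

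Put $U=U^A$, $k=\wu-U-u=-2\de_x^2\log(\tau/\tau^A)$ and $l=-2\de_x\de_y\log(\tau/\tau^A)$. Then
\[
k_y=l_x,\qquad k_t+k_{xxx}+3l_y=3\big(k^2+2k(U+u)+2Uu\big)_x .
\]
Work on a bounded time interval. A derivative of $\de_x\log\tau$ of positive order is the $\zeta$-average of the same derivative of $\de_xZ_I$, plus cumulants of order at least two of bounded functions. The average is in $L^2\cap L^\infty$ by Lemma \ref{smooth}. The cumulants are $O(\sum_j\omega_j)$, and $\sup_y\int\omega_j\,dx\lesssim1$ by \eqref{weights}. With \eqref{lines}, we conclude that $k$, $l$ and their derivatives are bounded, and that their squares have integral $O(Y)$ over $|y|<2Y$ for $Y\ge1$.

Let $\phi$ be a smooth cutoff function of $y/Y$, supported in $|y|<2Y$. Then
\[
\frac d{dt}\int\phi k^2=6\int\phi_ykl+6\int\phi(U+u)_xk^2+12\int\phi k(Uu)_x\lesssim1+\int\phi k^2,
\]
uniformly in $Y$. The same computation for the differentiated equation gives
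\[
\frac d{dt}\int\phi k_x^2\lesssim1+\int\phi(k^2+k_x^2).
\]
Both bounds also hold backwards in time. Since $k(0)=g-u(0)\in H^\infty$, Gronwall's inequality shows that $k$ and $k_x$ belong to $L^\infty_\loc(\R;L^2)$.
\end{proof}

\section{The range of the addition map}\label{sec:range}

\begin{theorem}\label{range}
Let $A\in\Gr$ and $g\in C_c^\infty(\R^2)$, and put $t=0$. There are $u\in H^\infty$, elementary solutions $\psi_1,\dots,\psi_M$ for $u$ with all $Z_j$ bounded, and a point $B$ of the positroid cell of $A$, such that
\[
U^A+g=u-2\de_x^2\log\sum_IB_I\tau_I,\qquad\|u\|\le\|g\| .
\]
\end{theorem}

\begin{proof}
Let $g$ be supported in $|y|<R$. Let $\G$ be the space of smooth functions all of whose derivatives are $O(e^{-k|x|})$ for every $k$, locally uniformly in $y$.

\step1 \emph{A chain of Darboux transformations.} Consider the subspaces $A\cap\R^{[k]}$ and $A+\R^{[M]\setminus[k]}$, for $0\le k\le M$. The nonzero Pl\"ucker coordinates of each are among those of $A$, so they are totally non-negative. They form a complete flag $A^0\subset\dots\subset A^M$ with $A^N=A$. Put $U^{(n)}=U^{A^n}$ and $\chi_n^0=\tau^{A^n}/\tau^{A^{n-1}}>0$. Then $L_{U^{(n-1)}}\chi_n^0=0$ and $U^{(0)}=U^{(M)}=0$. All derivatives of $\log\chi_n^0$ of positive order are bounded.

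We perturb this chain, starting from $u^{(N)}=U^A+g$. For $n=N,\dots,1$, solve
\[
-m_y=m_{xx}-2(\log\chi_n^0)_xm_x-(u^{(n)}-U^{(n)})m,\qquad m=1\text{ for }y\ge R,
\]
and set $\chi_n=\chi_n^0/m$ and $u^{(n-1)}=u^{(n)}+2(\log\chi_n)_{xx}$. For $n=N+1,\dots,M$, solve
\[
m_y=m_{xx}+2(\log\chi_n^0)_xm_x-(u^{(n-1)}-U^{(n-1)})m,\qquad m=1\text{ for }y\le-R,
\]
and set $\chi_n=\chi_n^0m$ and $u^{(n)}=u^{(n-1)}-2(\log\chi_n)_{xx}$.

At each stage, energy estimates with exponential weights give $m-1\in\G$, and the maximum principle gives $m>0$. Hence for all $n$
\[
L_{u^{(n-1)}}\chi_n=0,\qquad u^{(n)}=u^{(n-1)}-2(\log\chi_n)_{xx},\qquad\log(\chi_n/\chi_n^0)\in\G .
\]
We put $u=u^{(0)}$. Then $u=0$ for $y\ge R$, and $u^{(M)}=0$ for $y\le-R$. If $g$ is replaced by $sg$, all these objects depend smoothly on $s\in\R$.

Let $a_n=(\log\chi_n)_x$ and $P_n=(\de_x-a_n)\cdots(\de_x-a_1)$. Since $L_{u^{(n)}}P_n=P_nL_u$, the equation $L_uf=0$ restricted to $\ker P_n$ is a linear system of $n$ ordinary differential equations in $y$. So the space $E_n=\{f:P_nf=L_uf=0\}$ has dimension $n$, and it restricts bijectively to the kernel of $P_n$ on each horizontal line. Choose $f_n\in E_n$ with $P_{n-1}f_n=\chi_n$. Then
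\begin{equation}\label{flagbasis}
\Wr(f_1,\dots,f_n)=\chi_1\cdots\chi_n,\qquad U^A+g=u-2\de_x^2\log\Wr(f_1,\dots,f_N).
\end{equation}

\step2 \emph{The inequality $\|u\|\le\|g\|$.} Apply the same construction to the adjoint of $P_N$. It gives solutions $\phi_1,\dots,\phi_N$ of $L^*_{U^A+g}\phi=0$, with at most exponential growth in $x$, such that
\[
\Wr(\phi_1,\dots,\phi_k)=(\chi_N\cdots\chi_{N-k+1})^{-1}.
\]
We may choose them independent of $g$ for $y\ge R$. The determinant $\Phi=\det(\phi_k(x_l,y))$ solves
\[
-\Phi_y=\sum_l\big(\de_{x_l}^2-(U^A+g)(x_l,y)\big)\Phi
\]
in the chamber $x_1<\dots<x_N$. It vanishes on the boundary, and by \eqref{polya} it is positive at $y=R$.

Replace $g$ by $sg$. For $y<R$, the Feynman--Kac formula writes $\Phi$ as $\mathbb E[\Xi e^{-s\Sigma}]$. The expectation is over Brownian motion killed at the boundary of the chamber, and the variables $\Xi\ge0$ and $\Sigma$ do not depend on $s$. This is the Karlin--McGregor formula. By H\"older's inequality, $\log\Phi$ is convex in $s$. Divide $\Phi$ by the Vandermonde determinant and let all $x_l\to x$. We find that
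\[
\Lambda_s(x,y):=\sum_{n\le N}\log(\chi_n^0/\chi_n)\quad\text{is convex in }s,\qquad\Lambda_0=0 .
\]
Consequently, with a dot denoting $\de_s$ at $s=0$,
\[
D(y):=\int_\R(\Lambda_1-\dot\Lambda)\,dx\ge0,\qquad D(y)=0\text{ for }y\ge R .
\]

On the other hand, \eqref{link} implies the identity
\[
u'^2-u^2=\big(4vV_y-\tfrac43v^3\big)_x-2V_{yy}-(u+u')_y .
\]
Apply it to the first $N$ links of the chain, subtract the unperturbed identities, sum, and integrate in $x$. For every $n$ we have $\int(u^{(n)}-U^{(n)})\,dx=s\int g\,dx$. Therefore
\[
\int(2sU^Ag+s^2g^2-u^2)\,dx=2\de_y^2\int\Lambda_s\,dx-2Ns\,\de_y\int g\,dx .
\]
Here $u=O(s)$. Subtracting the derivative at $s=0$ from the value at $s=1$ gives
\[
2D''(y)=\int(g^2-u^2)\,dx .
\]
By Taylor's formula, for $Y<R$,
\[
\int_Y^R\frac{y-Y}{R-Y}\int(g^2-u^2)\,dx\,dy=\frac{2D(Y)}{R-Y}\ge0 .
\]
Let $Y\to-\infty$. Monotone convergence yields $\|u\|\le\|g\|$.

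\step3 \emph{The functions $\psi_j$.} The operator $P_M-\prod_j(\de_x-\lambda_j)$ has coefficients in $\G$. By variation of constants, each $f\in E_M$ satisfies
\[
f=\sum_jc_j^\pm(f)e^{\theta_j}+O(e^{-k|x|})\qquad\text{as }x\to\pm\infty,
\]
for every $k$, and this expansion may be differentiated. The coefficients $c_j^\pm(f)$ do not depend on $y$, because $L_uf=0$ and $u\in\G$.

Since $\chi_n\asymp\chi_n^0$, formula \eqref{polya} gives
\begin{equation}\label{compare}
\det\big(f_n(x_l,y)\big)\asymp\det\big(e^{\theta_j(x_l,y)}\big)\qquad\text{for }x_1<\dots<x_M,
\end{equation}
locally uniformly in $y$. Fix $j$. Take $x_l=l-X$ for $l<j$, $x_j=x$, and $x_l=l+X$ for $l>j$. Divide \eqref{compare} by the two minors $\det(e^{\theta_i(x_l,y)})_{i,l<j}$ and $\det(e^{\theta_i(x_l,y)})_{i,l>j}$, and let $X\to\infty$. The right side tends to $e^{\theta_j(x,y)}$. The left side tends to
\[
\psi_j(x,y):=\det\big(c_1^-(f_n),\dots,c_{j-1}^-(f_n),\,f_n(x,y),\,c_{j+1}^+(f_n),\dots,c^+_M(f_n)\big)_{n\le M}.
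\]
Thus $\psi_j\in E_M$ and $\psi_j\asymp e^{\theta_j}$, locally uniformly in $y$. In particular the $\psi_j$ form a basis of $E_M$. The function $m_j=e^{-\theta_j}\psi_j$ has positive limits as $x\to\pm\infty$, and $\de_xm_j$ is a Schwartz function of $x$, locally uniformly in $y$.

\step4 \emph{Large $|y|$.} For $y\ge R$, the function $m_j$ solves the heat equation with drift $m_y=m_{xx}+2\lambda_jm_x$. So $m_j\asymp1$ there, and for $k\ge1$
\begin{equation}\label{heat}
\|\de_x^km_j\|_{L^\infty_x}\lesssim(1+|y|)^{-k/2},\qquad\|\de_x^km_j\|_{L^2_x}\lesssim(1+|y|)^{1/4-k/2}.
\end{equation}
For $y\le-R$ we use the dual basis $\psi_j^*$ from \eqref{dual}, which solves $L_0^*\psi_j^*=0$ there. At $y=-R$, the function $m_j^*=(-1)^{M-j}e^{\theta_j}\psi^*_j$ has positive limits as $x\to\pm\infty$ and a Schwartz derivative. It solves a heat equation with drift in the direction of decreasing $y$. So for $y$ sufficiently negative, $m_j^*\asymp1$ and $m_j^*$ satisfies \eqref{heat}. Moreover
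\[
\Wr(\psi_j^*:j\in J)=\pm\Delta_Je^{-\theta(J)}(1+Q_J)\prod_{j\in J}m_j^*,
\]
where $Q_J$ is a polynomial, without constant term, in the quotients $\de_x^km_j^*/m_j^*$, $k\ge1$. In this region
\[
\psi_j=\pm\frac{\Wr(\psi_i^*:i\ne j)}{\Wr(\psi_1^*,\dots,\psi_M^*)},\qquad u=-2\de_x^2\log|\Wr(\psi^*_1,\dots,\psi_M^*)| .
\]
By \eqref{heat}, the second derivatives of $m_j$ and $m_j^*$, and the products of two first derivatives, are $O(|y|^{-3/4})$ in $L^2_x$. It follows that, on all of $\R^2$, the function $Z_j=\log m_j$ is bounded, $z_j\in L^\infty_yL^2_x$, $\de_xz_j\in L^2$ and $u\in H^\infty$. So the $\psi_j$ are elementary solutions.

\step5 \emph{The point $B$.} Let $B=\{b\in\R^M:\sum b_j\psi_j\in E_N\}$. By \eqref{flagbasis} and the Cauchy--Binet formula, $U^A+g$ has the required form. It remains to show that $B$ lies in the cell of $A$.

On any horizontal line, $\sum b_k\psi_k=O(e^{\lambda_ix}+e^{\lambda_jx})$ if and only if $b$ is supported in the interval $C=[i,j]$. On the line $y=R$, the operator $P_N$ is the unperturbed one. Hence $\dim(B\cap\R^C)=\dim(A\cap\R^C)$.

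Similarly, $\sum b_k\psi_k^*=O(e^{-\lambda_ix}+e^{-\lambda_jx})$ if and only if $b$ is supported in $C$. The vectors $b\in B^\perp$ correspond to the span of $f^*_{N+1},\dots,f_M^*$. This span is the kernel of the adjoint of $(\de_x-a_M)\cdots(\de_x-a_{N+1})$, and that operator is unperturbed on $y=-R$. Hence $\dim(B^\perp\cap\R^C)=\dim(A^\perp\cap\R^C)$. By \eqref{rank}, $\rk_B=\rk_A$ on all cyclic intervals.

Replace $g$ by $sg$ again. The point $B(s)$ is continuous in $s$, and $B(0)=A$. By \eqref{oh}, $B(s)_I=0$ whenever $A_I=0$. Also by \eqref{oh}, if $B(s)\in\Gr$, then $B(s)$ has the same bases as $A$. So the set of $s$ with $B(s)\in\Gr$ is both open and closed. Thus $B(1)$ lies in the cell of $A$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{A}}

\step1 \emph{Passage to $L^2$ data.} Let $g_n\in C_c^\infty$ converge to $g$ in $L^2$. Theorem \ref{range} and Proposition \ref{flow} give points $B_n$ and time-dependent cubes with $\|u_n(t)\|\le\|g_n\|$. Their additions are the solutions $\wu_n$ with data $U^A(0)+g_n$.

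We normalize the cubes. Multiplying the $\psi_j$ by positive constants, and changing $B_n$ within its cell accordingly, we arrange that $\int\rho Z_j(0)=0$. Multiplying all $\psi_j$ by a common function of $t$, we arrange that $\int\rho Z_1(t)=0$ for all $t$. Neither operation affects \eqref{add} or \eqref{time}. By \eqref{time} and Lemma \ref{one},
\begin{equation}\label{origin}
\Big|\int\rho Z_j(t)\Big|\lesssim|t|\,\|g_n\| .
\end{equation}
By \eqref{time} and \eqref{mkp}, the functions $Z_j-Z_1$ and $z_1$ are equicontinuous in $t$ as distributions. Pass to a subsequence along which they converge for all $t$, the points $B_n$ tend to some $B\in\Gr$, and the functions $u_K(0)$ converge weakly. By Proposition \ref{cauchy}(c), the $u_K(t)$ then converge weakly to solutions of \eqref{KP}.

By \eqref{c1} and \eqref{c2}, a normalized cube is determined by $u$, $z_1$ and the differences $Z_j-Z_1$. So Lemma \ref{bounds} shows that the cubes converge at every time, and that the limiting $Z_K$ are continuous in $(t,\bx)$. The limit satisfies $\|u(t)\|\le\|g\|$, \eqref{time}, and \eqref{origin} with $g$ in place of $g_n$. Since $\wu_n(t)-\wu(t)\to0$ in $L^2$, formula \eqref{add} holds for $\wu(t)$ at all times.

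Define $\beta$ by \eqref{beta}. Proposition \ref{static}, \eqref{b3} and \eqref{origin} give \eqref{A1} and \eqref{A2}.

\step2 \emph{The cell of $B$.} Every basis of $B$ is a basis of $A$. At $t=0$, let $\Pi_A(\bx)$ be the maximum of $\theta(I)$ over the bases of $A$, and define $\Pi_B\le\Pi_A$ likewise. The function $l=\log(\tau/\tau^A)$ satisfies $2l_{xx}=u-g\in L^2$. By \eqref{b3},
\[
R^{-1}l(R\bx)\to\Pi_B-\Pi_A\qquad\text{locally uniformly as }R\to\infty .
\]
This rescaling preserves $\|l_{xx}\|$. So the piecewise linear function $\Pi_B-\Pi_A$ has its second $x$-derivative in $L^2$, and it must be affine in $x$. Being non-positive, it is independent of $x$. Comparing slopes as $x\to+\infty$ shows that the maximal basis $I^*$ of $A$ is a basis of $B$. Therefore $\Pi_B=\Pi_A$.

Let $C$ be a cyclic interval. Since $\theta_j$ is quadratic in $\lambda_j$, there is a point $\bx$ where the $\theta_j$ are distinct and those with $j\in C$ are the largest. The basis $I$ of $A$ that maximizes $\theta(I)$ there has $|I\cap C|=\rk_A(C)$. It is a basis of $B$, because $\Pi_B=\Pi_A$. Hence $\rk_B(C)=\rk_A(C)$, and by \eqref{oh} the point $B$ lies in the cell of $A$.

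\step3 \emph{The distance from $A$ to $B$.} Let $\mathbb D$ be the unit disc. At $t=0$, estimates \eqref{A1} and \eqref{A2} give $\|U^B-U^A\|_{L^2(\mathbb D)}\lesssim\|g\|$. It suffices to prove that
\begin{equation}\label{immersion}
\dist(A,B)\le C_A\|U^B-U^A\|_{L^2(\mathbb D)}
\end{equation}
for all $B$ in the closure of the cell of $A$. The operator
\[
W^B=\sum_Ip_I^B(\theta)\prod_{i\in I}(\de_x-\lambda_i)=\sum_kw_k\de_x^{N-k}
\]
has kernel $\{\sum b_je^{\theta_j}:b\in B\}$ and intertwines $L_0$ with $L_{U^B}$. Hence
\begin{equation}\label{recursion}
w_0=1,\qquad2\de_xw_{k+1}=(\de_y-\de_x^2+U^B)w_k .
\end{equation}
Suppose $U^B=U^A$ on $\mathbb D$. By analyticity this holds on $\R^2$. The integral $\int U^B\,dx$ is $-2$ times the difference between the largest and smallest $\lambda(I)$ over the bases of $B$. So $B$ has the same minimal basis as $A$, and $W^B-W^A\to0$ as $x\to-\infty$. By \eqref{recursion}, $W^B=W^A$, and so $B=A$.

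If \eqref{immersion} failed, compactness would therefore give a tangent vector $\dot A\ne0$ at $A$ such that $\dot U=0$, and such that $\dot A_I=0$ whenever $A_I=0$. Then $\dot W\to0$ as $x\to-\infty$, and the linearization of \eqref{recursion} gives $\dot W=0$. Thus $\dot A=0$, a contradiction.\qed

\subsection{Proof of Theorem \ref{B}}
We keep the limiting cubes above and take $r=u_{I_*}$. Each $u_K$ is an $L^2$ solution. By Proposition \ref{decay} in the appendix,
\begin{equation}\label{Fdecay}
\int_{x+\sigma y>(3\sigma^2+c)t}F(t)^2\longrightarrow0\qquad\text{for all }\sigma\in\R,\ c>0 .
\end{equation}
This includes the last statement of the theorem.

By \eqref{Fdecay} and \eqref{halfline}, on the unit disc centred at $(t,0)$ we have $u(t)\to0$ in $L^2$ and $z_j(t)\to0$ in $L^6$. So \eqref{time} shows that
\[
\frac d{dt}\int\rho(x-t,y)(Z_j-Z_1)\,dx\,dy\longrightarrow0 .
\]
With \eqref{b3} and the normalization of $Z_1$, this gives
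\begin{equation}\label{sublinear}
|Z_j(t,\bx)|\le o(t)+C|\bx|^{1/2}.
\end{equation}
In particular $\beta(t,0)=o(t)$.

Let $\nu\in\mathcal N$ involve $i<j$. Put $\sigma=\lambda_i+\lambda_j$ and $\kappa=\lambda_j-\lambda_i$, so that
\[
\theta_j-\theta_i=\kappa\big(x+\sigma y-(3\sigma^2+\kappa^2)t\big).
\]
Choose $\delta>0$ with $3(\sigma\pm\delta)^2+\delta\le3\sigma^2+\kappa^2/2$. Outside the two half-planes
\[
x+(\sigma\pm\delta)y>\big(3(\sigma\pm\delta)^2+\delta\big)t,
\]
we have $\theta_j-\theta_i\le-\kappa(\kappa^2t/2+\delta|y|)$. Hence $\theta_j-\theta_i\le-c'(t+|\bx|)$ there, for some $c'>0$. By \eqref{nu} and \eqref{sublinear}, $\eta(\nu)\to0$ uniformly in this region. On the two half-planes we use \eqref{Fdecay}. Thus $\int\ba F^2\to0$, and Proposition \ref{static} completes the proof.\qed

\subsection{Proof of Theorem \ref{C}}
The quantity $|\cdot|_{L^2_\ph}$ is $1$-Lipschitz under $L^2$ perturbations. So we may assume $\wu(0)-\ph\in C_c^\infty$. By Theorem \ref{range} and Proposition \ref{flow}, $\wu=u-2v_x$, where $\|u(t)\|$ is constant and $v=\de_x\log(B_1\psi_1+B_2\psi_2)$. It suffices to prove, at each time, that
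\begin{equation}\label{twosided}
\tfrac13\|u\|\le|\wu|_{L^2_\ph}\le\sqrt{27}\,\|u\| .
\end{equation}

Write $f_\sigma=f(x-\sigma(y))$. We have $v=\tanh(\nu/2)+\zeta_1z_1+\zeta_2z_2$, with $\nu_x=2+z_2-z_1$. Let $\gamma(y)$ be the zero of $\nu(\cdot,y)$. Then $|\nu-2(x-\gamma)|\le\|z_2-z_1\|_{L^2_x}|x-\gamma|^{1/2}$, and Lemma \ref{one} gives
\begin{equation}\label{kink}
\|v-\tanh_\gamma\|_{L^2_x}\to0\qquad\text{as }y\to\pm\infty .
\end{equation}
For a shift $\sigma(y)$, put $z=v-\tanh_\sigma$, $h=\wu-\ph_\sigma=u-2z_x$ and $m=\int\sech^2_\sigma z\,dx$. The two equations \eqref{miura}, with $u'=\wu$, give
\begin{equation}\label{two}
\frac12\frac d{dy}\int z^2dx=\int(\sech_\sigma^2z^2-z_x^2+uz_x)\,dx+\sigma'm=\int(\sech_\sigma^2z^2+z_x^2+hz_x)\,dx+\sigma'm .
\end{equation}

For the upper bound in \eqref{twosided}, we choose the shift dynamically, as Kang and Vasseur \cite{KV} do for viscous shocks. Solve $\sigma'=-m$ for $y\ge-Y$, with $\sigma(-Y)=\gamma(-Y)$. In the variable $\tanh(x-\sigma)$, the Poincar\'e inequality for the Legendre operator reads
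\[
\int\sech_\sigma^2z^2\,dx\le\frac12m^2+\frac12\int z_x^2\,dx .
\]
So the first form of \eqref{two} gives
\[
\frac12\frac d{dy}\int z^2dx+\frac14\int z_x^2\,dx+\frac12\sigma'^2\le\int u^2dx .
\]
As $Y\to\infty$, \eqref{kink} shows that $z(\cdot,0)$ stays bounded in $L^2$, so $\sigma(0)$ stays bounded. A subsequence of the shifts therefore converges locally uniformly. The limit satisfies $\frac14\|z_x\|^2+\frac12\|\sigma'\|_{L^2}^2\le\|u\|^2$. Hence $\|h\|^2+\|\sigma'\|_{L^2}^2\le27\|u\|^2$.

For the lower bound, take any $\sigma$ with $\sigma'\in L^2$ and $h\in L^2$. Then $z_x\in L^2(\R^2)$, so $\|z_x\|_{L^2_x}\to0$ along a sequence $y\to+\infty$. By \eqref{kink}, along this sequence $\sech^2_\gamma-\sech^2_\sigma\to0$ in $H^{-1}(\R)$. Thus $\gamma-\sigma\to0$ and $\|z\|_{L^2_x}\to0$ along it. Since $m^2\le2\int\sech^2_\sigma z^2dx$, the second form of \eqref{two} gives
\[
\frac d{dy}\int z^2dx\ge\int(z_x^2-h^2)\,dx-\sigma'^2 .
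\]
Integrating, $\|z_x\|^2\le\|h\|^2+\|\sigma'\|_{L^2}^2$. Therefore $\|u\|\le\|h\|+2\|z_x\|\le3(\|h\|^2+\|\sigma'\|_{L^2}^2)^{1/2}$. This proves \eqref{twosided}, and $3\sqrt{27}<16$.\qed

\appendix
\section{Decay of \texorpdfstring{$L^2$}{L2} solutions ahead of the radiation}

The two virial identities used below go back to \cite{dBM} and \cite{KM}. See \cite{MMPP} for other regions of decay for large data. The identity for KP-II has a sign only where the solution is locally small. The identity for mKP-II always has a sign, and we use it to show that concentration is rare at the front of the solution.

\begin{proposition}\label{decay}
Let $u$ solve \eqref{KP} with $u(0)\in L^2$. For all $\sigma\in\R$ and $c>0$, the $L^2$ norm of $u(t)$ on $\{x+\sigma y>(3\sigma^2+c)t\}$ tends to zero as $t\to+\infty$.
\end{proposition}

\begin{proof}
By the Galilean symmetry we may take $\sigma=0$. Fix $L\ge1$ with $L^{-2}\le c/2$, and let $\chi(x)=\eta(x/L)$. Then $\chi'\le\chi$, $|\chi''|\le\chi'/L$ and $|\chi'''|\le\frac c2\chi'$. Put
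\[
m(t,\xi)=\int\chi(x-ct-\xi)u^2,\qquad\mu=-\de_\xi m .
\]
Constants depend only on $c$ and on a bound for $\|u\|$. In Steps 1--3 we assume $u(0)\in C_c^\infty$.

\step1 \emph{The virial identity for KP-II.} With $w=\de_x^{-1}u_y$,
\[
\de_tm=\int(\chi'''-c\chi')u^2-\int\chi'(3u_x^2+3w^2+4u^3).
\]
To justify this, remove the small $x$-frequencies and pass to the limit using \eqref{smoothing}.

Let $n(a)$ and $e(a)$ be the integrals of $u^2$ and of $u^2+u_x^2+w^2$ over $|x-a|<2$. Let $f$ be $u$ multiplied by a cutoff function of $x-a$ that is supported there and equals $1$ for $|x-a|\le1$. Since $u_y=w_x$,
\[
\sup_y\int f^2dx\lesssim e,\qquad\int\sup_xf^2\,dy\lesssim(ne)^{1/2}.
\]
So $\int f^4\lesssim n^{1/2}e^{3/2}$, and $\int|f|^3\lesssim(ne)^{3/4}\le\delta e+C_\delta n^3$. Integrating in $a$ against $\chi'(a-ct-\xi)$, we get
\begin{equation}\label{virial}
\de_tm\le b:=C\int\chi'(h)\,n(ct+\xi+h)^3\,dh\le C_1\mu .
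\end{equation}
Now $n(ct+\xi+h)\lesssim\min\{1,e^{|h|/L}\mu(t,\xi)\}$ and $\int n(a)\,da\lesssim1$. So, for $0<\delta<1$, the integral of $b$ over $\{\xi:\mu<\delta\}$ is
\[
\lesssim\int\chi'(h)\min\{1,\delta e^{|h|/L}\}^2dh\lesssim\delta .
\]
Thus, for any measurable set $\Gamma\subset\R$,
\begin{equation}\label{rare}
\int_\Gamma b\,d\xi\lesssim\delta+\delta^{-1}\int_\Gamma\mu^2d\xi .
\end{equation}

By \eqref{virial} and the Galilean symmetry, the integrals $\int\chi(x\pm y-(3+c+C_1)t-\xi)u^2$ are non-increasing in $t$. Let $T\ge1$ and $Y=(5+c+C_1)T$. Splitting at $x=-T$, we obtain for $0\le t\le T$
\begin{equation}\label{tail}
\int_{|y|>Y}\chi(x)u(t)^2\lesssim\Theta(T):=\chi(-T)+\sum_\pm\int\chi(x\pm y-T)u(0)^2 .
\end{equation}

\step2 \emph{The running maximum.} Let $m^*(t,\xi)=\max_{0\le s\le t}m(s,\xi)$ and $\mu^*=-\de_\xi m^*\ge0$. The function $m^*$ is Lipschitz, and $\int\mu^*d\xi\le\|u\|^2$. Almost everywhere on $\{m^*=m\}$ we have $\mu^*=\mu$ and $\de_tm^*\le b$. Elsewhere $\de_tm^*=0$. Integrate over $0<t<T$ and $0<\xi<cT$, and use \eqref{rare}:
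\begin{equation}\label{running}
cT\,m(T,cT)\le\int_0^{cT}m(0,\xi)\,d\xi+C\delta T+\frac C\delta\int_0^T\!\!\int_0^\infty\mu^*\mu\,d\xi\,dt .
\end{equation}

\step3 \emph{The virial identity for mKP-II.} Solve $L_{u(0)}\psi=0$ with $\psi=1$ for very negative $y$. By the maximum principle and the heat estimates \eqref{heat}, $\psi$ is an elementary solution with parameter $0$, and $\log\psi$ is bounded. Evolve it by Lemma \ref{evolve}, and put $v=\de_x\log\psi$ and $q=v_x-u$. Equations \eqref{miura} and \eqref{mkp} give
\[
(v^2)_t+\big((v^2)_{xx}-3v_x^2-3q^2\big)_x+(6vq+4v^3)_y=0 .
\]
Consider the bounded non-negative weight
\[
a(t,x)=\int\big(\|u\|^2-m^*(t,\xi)\big)\chi'(x-ct-\xi)\,d\xi .
\]
It satisfies $a_x=\int\mu^*\chi'(x-ct-\xi)\,d\xi\ge0$. Since $\de_tm^*\ge0$, it also satisfies $a_t+a_{xxx}\le0$.

Test the identity against $a$ times a cutoff function of $y/Y$. By Lemma \ref{one}, $\int_{|y|<2Y}(|vq|+|v|^3)\lesssim Y^{3/4}$. Also $u^2\le2(v_x^2+q^2)$. We obtain
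\[
\int_0^T\!\!\int_{|y|<Y}a_xu^2\lesssim\int_{|y|<2Y}v(0)^2+T^{3/4}.
\]
For $\xi\ge0$, the part of $\mu$ that comes from $|y|>Y$ is bounded by \eqref{tail}. So \eqref{running} becomes
\begin{equation}\label{final}
m(T,cT)\lesssim\frac1T\int_0^{cT}m(0,\xi)\,d\xi+\delta+\frac1\delta\Big(\frac1T\int_{|y|<2Y}v(0)^2+T^{-1/4}+\Theta(T)\Big).
\end{equation}

\step4 \emph{General data.} Approximate $u(0)$ in $L^2$ by $u_n\in C_c^\infty$. Let $v_n$ be the corresponding functions at $t=0$, and let $u_n'=u_n-2\de_xv_n$. By Lemma \ref{bounds} with $M=1$, a subsequence of $(u_n,v_n,u_n')$ converges to a solution $(u(0),v,u')$ of \eqref{burgers}. By Lemma \ref{one},
\[
\|u'\|=\|u(0)\|=\lim\|u_n'\|,
\]
so $u_n'\to u'$ strongly. By \eqref{energy}, $\|v_n(\cdot,y)\|_{L^2_x}\to\|v(\cdot,y)\|_{L^2_x}$ uniformly in $y$. Thus \eqref{final} holds for $u$, with this $v$ in place of $v(0)$.

Finally, $\|v(\cdot,y)\|_{L^2_x}\to0$ as $|y|\to\infty$, and $m(0,\xi)\to0$ as $\xi\to+\infty$. Let $T\to\infty$ in \eqref{final}, and then let $\delta\to0$. We find that $\int_{x>2cT}u(T)^2\le2m(T,cT)\to0$. Since $c>0$ is arbitrary, the proof is complete.
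\end{proof}

\end{document}
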